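\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HA}{\mathbb{H}}
\newcommand{\dev}{\operatorname{dev}}

\title[]{Convex Projective Structures on Ramified Covers of Hyperbolic Manifolds}
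\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-manifold glued cyclically from $k$ compact hyperbolic wedges, as in the examples of Gromov and Thurston. Is $M$ a quotient of a convex domain in projective space? Kapovich showed that it is for certain cone angles slightly below $2\pi$, which leaves out the ramified covers.

We prove that $M$ is strictly convex projective, whatever its cone angle, as soon as the wedges are acute and $k\ge 6$. The structures come in a family with $k-4$ parameters, and their holonomy is Zariski-dense if the cone angle differs from $2\pi$. It follows that closed strictly convex projective manifolds of a fixed dimension $n\ge4$ satisfy no uniform curvature pinching.
\end{abstract}

\maketitle

\section{Gromov--Thurston Manifolds}

Fix integers $n\ge3$ and $m\ge3$. Gromov and Thurston \cite{GT87} constructed closed hyperbolic $n$-manifolds $V$ with an isometric action of the dihedral group of order $2m$, whose quotient is a manifold with two totally geodesic faces meeting at the angle $\pi/m$. Reflecting this quotient alternately in its two faces, and closing up after $2j$ copies, gives a closed manifold $M_j$. It carries a hyperbolic metric with cone angle $2\pi j/m$ along a submanifold $N$ of codimension two. Thus $M_m=V$, and $M_{dm}$ is the $d$-fold cyclic cover of $V$ ramified along $N$. Our subject is the following.

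\begin{problem}\label{mainproblem}
Which of the manifolds $M_j$ admit a convex real projective structure? In particular, do the ramified covers admit one?
\end{problem}

The classical closed convex projective manifolds are the hyperbolic manifolds, together with their deformations by the bending construction of Johnson--Millson \cite{JM87}. Benoist \cite{Benoist06} found a strictly convex example in dimension four whose fundamental group is not quasi-isometric to $\HA^4$. Kapovich \cite{Kapovich07} then obtained non-hyperbolic strictly convex examples in every dimension $n\ge4$, by solving Problem~\ref{mainproblem} for $j=m-1$ when $m\ge8$ is divisible by $4$.

For cone angles above $2\pi$, the known geometry is of another kind. Monclair--Schlenker--Tholozan \cite{MST23} realized $M_j$, $j>m$, as a Cauchy hypersurface of an anti-de Sitter spacetime. To our knowledge, no convex projective structure on a non-hyperbolic $M_j$ with $j>m$ has been constructed; see Table~\ref{tab:known}.

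There are two difficulties. First, bending must remove an excess of angle which may be arbitrarily large, and centrally symmetric bending cannot remove any excess at all (Remark~\ref{rem:symmetric}). Second, there is in general no convex structure on $M_j$ to start from, so convexity cannot be deduced from an openness theorem.

We work with a class that allows the pieces and their angles to differ.

\begin{definition}\label{def:book}
A \emph{wedge} of angle $\theta\in(0,\pi)$ is a compact hyperbolic $n$-manifold $W$ with corners, not necessarily connected, whose boundary is the union of two totally geodesic faces $F^-$ and $F^+$. We require that $F^-\cap F^+=\partial F^-=\partial F^+\neq\emptyset$, and that the dihedral angle along this corner be $\theta$. The wedge is \emph{acute} if $\theta<\pi/2$.

A \emph{book} is a closed connected manifold $M$ obtained from wedges $W_i$ of angles $\theta_i$ $(i\in\Z/k\Z,\ k\ge3)$ by isometries $F_{i-1}^+\to F_i^-$ whose cyclic composition is the identity on the corner. Its \emph{pages} are $F_i:=W_{i-1}\cap W_i$, its \emph{binding} is the common corner $N$, and its \emph{cone angle} is $\Theta:=\sum_i\theta_i$.
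\end{definition}

The manifold $M_j$ $(j\ge2)$ is a book with $k=2j$ and $\theta_i=\pi/m$.

\begin{table}[htb!]
\begin{tabular}{c|c|c}
Structure & Range & Reference\\
\hline
negatively curved metric on $M_j$ & $j>m$ & \cite{GT87}\\
\hline
anti-de Sitter structure on $M_j\times\R$ & $j>m$ & \cite{MST23}\\
\hline
convex projective structure on $M_j$ & $j=m-1$, $m\ge8$, $4\mid m$ & \cite{Kapovich07}\\
\hline
convex projective structure on $M_j$ & $j\ge3$, $m\ge3$ & Corollary~\ref{cor:GT}
\end{tabular}
\caption{Geometric structures associated with $M_j$}
\label{tab:known}
\end{table}

\section{Convex Projective Structures}

An open subset $\Omega$ of $\R P^n$ is \emph{properly convex} if it is convex and bounded in some affine chart. It is \emph{strictly convex} if, in addition, $\partial\Omega$ contains no segment.

\begin{definition}
A projective structure on a closed $n$-manifold $M$ is \emph{properly} (respectively, \emph{strictly}) \emph{convex} if its developing map is a homeomorphism from $\widetilde M$ onto a properly (respectively, strictly) convex set $\Omega$.
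\end{definition}

In that case the holonomy embeds $\Gamma:=\pi_1(M)$ discretely in $PGL(n+1,\R)$, and $M=\Gamma\backslash\Omega$. The group $\Gamma$ preserves the Hilbert metric of $\Omega$, for which projective segments are geodesics. Equivalent marked structures have conjugate holonomies. Every hyperbolic manifold, with or without corners, inherits a projective structure from the Klein model; we call it the \emph{Klein structure}.

We use the following results of Benoist, the first of which rests on work of Benz\'ecri \cite{Benzecri60}.

\begin{fact}[\cite{Benoist04}]\label{fact:benoist}
Let $M=\Gamma\backslash\Omega$ be a closed properly convex manifold.
\newline\noindent{\rm(1)} If $\Omega$ is not strictly convex, then some projective plane meets $\Omega$ in an open triangle.
\newline\noindent{\rm(2)} The set $\Omega$ is strictly convex if and only if $\Gamma$ is word hyperbolic.
\end{fact}

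\section{Existence Results}

Problem~\ref{mainproblem} now splits into three parts.

\begin{question}
Let $M$ be a book.
\begin{enumerate}[label=$(Q\arabic*).$]
\item Does $M$ admit a properly convex, or even a strictly convex, projective structure?
\item Can this structure be deformed?
\item Is its holonomy Zariski-dense?
\end{enumerate}
\end{question}

The answers require no assumption on the geometry of the wedges beyond their angles.

\begin{theorem}\label{thm:main}
Let $M$ be a book of dimension $n\ge3$ made of $k\ge6$ acute wedges.
\newline\noindent{\rm(1)} The manifold $M$ admits a strictly convex projective structure that restricts to the Klein structure on every wedge.
\newline\noindent{\rm(2)} There is a continuous family of such structures, parametrized by an open ball of dimension $k-4$, whose holonomies are pairwise nonconjugate.
\newline\noindent{\rm(3)} If $\Theta\neq2\pi$, the holonomy of every member of this family is Zariski-dense in $PGL(n+1,\R)$.
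\end{theorem}

\begin{remark}
The closest earlier work is the following.
\newline\noindent(1). Bending around the binding to remove a cone singularity goes back to Gromov--Thurston \cite{GT87}, for flat conformal structures. Kapovich \cite{Kapovich07} carried it over to projective geometry, and proved convexity by means of a convexity theorem for polyhedral complexes.
\newline\noindent(2). Blayac--Viaggi \cite{BV23} bend hyperbolic cone-manifolds projectively so that the meridian acquires infinite order. After drilling and doubling, they obtain convex manifolds that are not strictly convex.
\newline\noindent(3). Deformations of nonsingular hyperbolic manifolds along branched hypersurfaces are studied by Monroe \cite{Monroe26}.
\end{remark}

Theorem~\ref{thm:main} applies to the Gromov--Thurston manifolds as follows.

\begin{corollary}\label{cor:GT}
For all $n,m,j\ge3$, the manifold $M_j$ admits a family of strictly convex projective structures with $2j-4$ parameters. This includes the cyclic ramified covers $M_{dm}$ of every degree $d$.
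\end{corollary}

Gromov and Thurston \cite{GT87} proved that, for $n\ge4$, fixed $V$ and fixed $a\ge1$, the ramified covers of sufficiently large degree carry no Riemannian metric with sectional curvature in $[-a,-1]$. Hence:

\begin{corollary}
For every $n\ge4$ and $a\ge1$, there is a closed strictly convex projective $n$-manifold that carries no Riemannian metric with sectional curvature in $[-a,-1]$.
\end{corollary}

Fact~\ref{fact:benoist}~(2) gives a consequence for small cone angles as well. There the cone metric has positive curvature along $N$, and we do not assume that $N$ has a wide tubular neighborhood.

\begin{corollary}
Every book of dimension $n\ge3$ made of at least six acute wedges is aspherical and has word hyperbolic fundamental group.
\end{corollary}

\begin{remark}
We do not treat $M_1$ and $M_2$, nor ramified covers whose branch locus is not the binding of a book of acute wedges. The equations of Section~\ref{sec:closing} have no solution for four acute wedges, or for more than four right-angled ones.
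\end{remark}

The proof shares the idea of bending along several hypersurfaces with Kannaka--Kobayashi \cite{KK25,KK25long}. They bend along many disjoint hypersurfaces at once, each in a direction taken from a spherical harmonics summand of the Lie algebra, and use the independence of the parameters to reach the largest possible Zariski closure. The pages of a book are disjoint in $M\smallsetminus N$, so the same freedom is available there. We use it to make the holonomy around $N$ trivial.

Section~\ref{sec:closing} solves the resulting equations by Perron--Frobenius theory. Section~\ref{sec:bending} builds the projective structure, and Section~\ref{sec:convex} proves that it is strictly convex. Parts (2) and (3) of Theorem~\ref{thm:main} are proved in Section~\ref{sec:family}.

\section{Closing Condition for the Bending Parameters}
\label{sec:closing}

Fix $\theta=(\theta_i)_{i\in\Z/k\Z}$ with $0<\theta_i<\pi/2$, and put $c_i:=\cos\theta_i\in(0,1)$. We encode the bending parameters by a figure in the plane normal to the binding.

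\begin{definition}\label{def:polygon}
A \emph{$\theta$-polygon} consists of nonzero vectors $p_i\in\R^2$ and linear forms $\ell_i$ on $\R^2$ $(i\in\Z/k\Z)$ such that:
\begin{enumerate}[label=(\roman*)]
\item the counterclockwise angles from $p_i$ to $p_{i+1}$ lie in $(0,\pi)$ and add up to $2\pi$;
\item $\ell_i(p_i)=1$ and $\ell_i(p_{i+1})=\ell_{i+1}(p_i)=c_i$ for all $i$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:closing}
A $\theta$-polygon exists whenever $k\ge6$.
\end{proposition}

\begin{proof}
We first prescribe the directions of the $p_i$. Consider the convex set
\[
\mathcal A:=\Bigl\{\alpha\in\R^{\Z/k\Z}:\ \alpha_i>0,\ \ \alpha_{i-1}+\alpha_i<\pi,\ \ \sum_i\alpha_i=2\pi\Bigr\}.
\]
For $\alpha\in\mathcal A$, let $e_i$ be the unit vectors such that $e_1=(1,0)$ and the angle from $e_i$ to $e_{i+1}$ is $\alpha_i$. Then
\begin{equation}\label{eq:three}
\sin(\alpha_{i-1}+\alpha_i)\,e_i=\sin\alpha_i\,e_{i-1}+\sin\alpha_{i-1}\,e_{i+1}.
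\end{equation}
Given $x_i>0$, put $p_i:=e_i/x_i$. As $p_{i-1}$ and $p_{i+1}$ are independent, there is a unique linear form $\ell_i$ with $\ell_i(p_{i-1})=c_{i-1}$ and $\ell_i(p_{i+1})=c_i$. By \eqref{eq:three}, $\ell_i(e_i)=(Bx)_i$, where the matrix $B=B(\alpha)$ is defined by
\begin{equation}\label{eq:B}
(Bx)_i:=\frac{c_{i-1}\sin\alpha_i\;x_{i-1}+c_i\sin\alpha_{i-1}\;x_{i+1}}{\sin(\alpha_{i-1}+\alpha_i)}.
\end{equation}
So the remaining conditions $\ell_i(p_i)=1$ say exactly that $Bx=x$.

The matrix $B$ is nonnegative and irreducible. By the Perron--Frobenius theorem, its spectral radius $r(\alpha)$ is a simple eigenvalue with a positive eigenvector; in particular $r$ is real analytic on $\mathcal A$. It therefore suffices to find $\alpha$ with $r(\alpha)=1$. Since $\mathcal A$ is connected, we only need to show that $r-1$ takes both signs.

For the first sign, take
\[
\alpha_1=\alpha_3=\alpha_5=\frac{2\pi-(k-3)\varepsilon}{3},\qquad \alpha_i=\varepsilon\ \text{ otherwise}.
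\]
Since $k\ge6$, no two of the indices $1,3,5$ are adjacent, and $\alpha\in\mathcal A$ for small $\varepsilon>0$. In each pair $(\alpha_{i-1},\alpha_i)$, one angle is $\varepsilon$ and the other tends to $0$ or $2\pi/3$. Hence
\[
\frac{\sin\alpha_{i-1}+\sin\alpha_i}{\sin(\alpha_{i-1}+\alpha_i)}\longrightarrow1\qquad(\varepsilon\to0).
\]
As $\max_i c_i<1$, all row sums of $B$ are less than $1$ for small $\varepsilon$, and $r(\alpha)<1$.

For the second sign, take
\[
\alpha_1=\alpha_2=\frac\pi2-\varepsilon,\qquad \alpha_i=\frac{\pi+2\varepsilon}{k-2}\ \text{ otherwise}.
\]
Again $\alpha\in\mathcal A$ for small $\varepsilon>0$. The spectral radius of a nonnegative matrix is at least that of any principal submatrix, so
\[
r(\alpha)^2\ \ge\ B_{23}B_{32}
=\frac{c_2\sin\alpha_1}{\sin(\alpha_1+\alpha_2)}\cdot\frac{c_2\sin\alpha_3}{\sin(\alpha_2+\alpha_3)}.
\]
As $\varepsilon\to0$, the first factor tends to infinity and the second has a positive limit. Thus $r(\alpha)>1$ for small $\varepsilon$.
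\end{proof}

For the manifolds $M_j$ with $j>m$, one solution can be written down.

\begin{example}
Let $k=2j>2m$ and $c_i=c=\cos(\pi/m)$. Define $t>0$ by $c\cosh t=\cos(\pi/j)$, and put $\zeta:=\exp(t+\sqrt{-1}\,\pi/j)\in\C=\R^2$. Then
\[
\zeta(\zeta-c)=e^{2t}(c\zeta-1).
\]
For $0\le i\le j$, let $p_i:=\zeta^i$, and let $\ell_i$ be the real linear form equal to $1$ at $p_i$ and to $0$ at $\zeta^i(\zeta-c)$. The identity shows that $\ell_i(\zeta^{i\pm1})=c$. Let $\sigma$ be the real linear involution that fixes $1$ and negates $\zeta-c$. Since $\zeta^j$ is real, $\sigma$ preserves $p_0,\ell_0,p_j,\ell_j$. Setting $p_{-i}:=\sigma p_i$ and $\ell_{-i}:=\ell_i\circ\sigma$ completes a $\theta$-polygon, which consists of two arcs of spirals.
\end{example}

\section{Bending Construction for Books}
\label{sec:bending}

Let $M$ be a book with acute angles $\theta_i$, and fix a $\theta$-polygon. We first build a model of $M$ near its binding.

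Let $C_i\subset\R^2$ be the closed convex cone spanned by $p_i$ and $p_{i+1}$. These cones tile the plane. Let $g_i$ be the inner product on $\R^2$ for which $p_i$ and $p_{i+1}$ are unit vectors making the angle $\theta_i$. By Definition~\ref{def:polygon}~(ii),
\begin{equation}\label{eq:tangent}
g_{i-1}(p_i,\cdot)=\ell_i=g_i(p_i,\cdot).
\end{equation}
Write $\R^{n+1}=\R^{n-2,1}\oplus\R^2$, and consider the Lorentzian forms
\[
Q_i(z,y):=\langle z,z\rangle+g_i(y,y).
\]
Put $H_i:=\R^{n-2,1}\oplus\R p_i$ and $L_i:=\{0\}\oplus\ker\ell_i$. By \eqref{eq:tangent}, the forms $Q_{i-1}$ and $Q_i$ agree on the hyperplane $H_i$, and $L_i$ is the orthogonal complement of $H_i$ for both.

Define $Q(z,y):=Q_i(z,y)$ for $y\in C_i$. The differentials of $Q_{i-1}$ and $Q_i$ agree along $H_i$, so \emph{the function $Q$ is of class $C^1$}. Our model is
\[
X:=\{(z,y):Q(z,y)=-1,\ z\text{ future-pointing}\}=\bigcup_iX_i,
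\]
where $X_i$ is the part on which $y\in C_i$. Each $X_i$ is a sector of angle $\theta_i$ in the hyperboloid model of $Q_i$, and consecutive sectors meet along a hyperbolic half-hyperplane in $H_i$.

\begin{remark}
The form $Q_i$ is obtained from $Q_{i-1}$ by a linear map that fixes $H_i$ pointwise and dilates $L_i$. This is the projective bending of \cite{JM87}. In the language of \cite{KK25}, we have
\[
\mathfrak{sl}(n+1,\R)=\mathfrak{so}(n,1)\oplus V_2,
\]
with $V_2$ the irreducible module of spherical harmonics of degree two, and we bend along each page in the direction of the $\mathfrak{so}(n-1,1)$-fixed line of $V_2$.
\end{remark}

\begin{proposition}\label{prop:structure}
There are a homomorphism $\rho\colon\pi_1(M)\to GL(n+1,\R)$, with $|\det\rho|=1$, and a $\rho$-equivariant map $D\colon\widetilde M\to\R^{n+1}\smallsetminus\{0\}$ with the following property. Locally, $D$ is a linear automorphism composed with an open embedding into $X$ that sends each $W_i$ isometrically into $X_i$.
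\end{proposition}

\begin{proof}
Call an open embedding $U\to X$ of an open set $U\subset M$ \emph{admissible} if, for every $i$, the preimage of $X_i$ is $U\cap W_i$ and the embedding is a local isometry there. Admissible charts cover $M$. Indeed, near a point of $N$, a local isometry from $N$ to $\HA^{n-2}=\bigcap_iX_i$ extends uniquely to each wedge, and the extensions agree on the pages. Near any other point of a page, we start instead from a local isometry of that page. Interior points of wedges need no argument.

Consider a transition map between admissible charts, defined on a connected open set $O\subset X$. On each component of $O\cap\operatorname{int}X_i$ it is the restriction of an element of $O(Q_i)$. Suppose that two such components are adjacent along $H_i$, and let $A\in O(Q_{i-1})$ and $A'\in O(Q_i)$ be the corresponding elements. They preserve $H_i$ and agree on it. Both therefore preserve $L_i$ and act on it by $\pm1$. The sign is $+1$, because they preserve the two sides of $H_i$. Hence $A=A'$.

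The binding has codimension two and does not disconnect $O$. So the transition map is the restriction of a single linear map, of determinant $\pm1$. This map is unique, since $O$ spans $\R^{n+1}$. Continuation of one chart along paths gives $D$ and $\rho$.
\end{proof}

The map $(x,t)\mapsto tx$ is a homeomorphism from $X\times\R_{>0}$ onto an open cone. Thus $D$ followed by the projection to $\R P^n$ is a local homeomorphism. It defines a projective structure on $M$, which is the Klein structure on each wedge.

The projective charts induce the given smooth structure on each wedge. They also give $N$ a neighborhood $N\times\text{(disk)}$ in which the pages are products of $N$ with radii. By uniqueness of collars, they define the usual smooth structure of $M$ up to diffeomorphism.

\begin{remark}\label{rem:symmetric}
The following observation is not used in the proofs. The set $K=\bigcup_i\{y\in C_i:g_i(y,y)\le1\}$ is a convex body bounded by arcs of ellipses centered at $0$. If $h$ is its support function and $K^\circ$ its polar body, the Cauchy--Schwarz inequality gives
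\[
\Theta=\int_0^{2\pi}\sqrt{(h+h'')/h}\ \le\ 2\sqrt{\operatorname{area}(K)\operatorname{area}(K^\circ)}.
\]
When $K=-K$, the right side is at most $2\pi$ by the Blaschke--Santal\'o inequality. Ramified covers thus require asymmetric polygons.
\end{remark}

\section{Convexity of the Bent Structure}
\label{sec:convex}

We keep the notation of Section~\ref{sec:bending} and put $\Gamma:=\pi_1(M)$. Proper convexity is a case of Koszul's principle \cite{Koszul68} that an invariant convex function on a cocompact affine manifold forces convexity. Our function is only $C^1$, so we give the proof.

\begin{proposition}\label{prop:proper}
The projective structure defined by any $\theta$-polygon is properly convex.
\end{proposition}

Let $\widehat M:=\widetilde M\times\R_{>0}$. The local homeomorphism
\[
\dev\colon\widehat M\to\R^{n+1},\qquad \dev(x,t):=tD(x),
\]
makes $\widehat M$ an affine manifold, on which $\Gamma\times\R_{>0}$ acts affinely, properly and cocompactly. Fix an invariant Riemannian norm $\|\cdot\|$ on $\widehat M$. A \emph{segment} is a path in $\widehat M$ whose image under $\dev$ is affinely parametrized.

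Put $f(x,t):=t$ and $\varphi:=-\log f$. In an admissible chart $f=\sqrt{-Q}$, so $f$ and $\varphi$ are $C^1$. A line meets each convex set $\R^{n-2,1}\oplus C_i$ in an interval. Hence both functions are piecewise smooth along segments.

Consider a piece of a segment on which $Q=Q_i$. At a point $u$ of it, write the velocity as $\beta u+w$, with $\beta\in\R$ and $w$ orthogonal to $u$ for $Q_i$. Differentiating twice gives
\begin{equation}\label{eq:hessian}
\varphi''=\beta^2+\frac{Q_i(w)}{f^2},\qquad f''=-\frac{Q_i(w)}{f}.
\end{equation}
The form $Q_i$ is positive definite on $u^\perp$. So $f$ is concave and $\varphi$ is strictly convex along nonconstant segments. By cocompactness, there are constants $a,\delta>0$ such that:
\begin{enumerate}[label=(\alph*)]
\item along any segment $\gamma$, we have $(\varphi\circ\gamma)''\ge a\|\gamma'\|^2$ outside a discrete set;
\item a segment with initial velocity of norm at most $\delta$ is defined on $[0,1]$.
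\end{enumerate}

\begin{lemma}\label{lem:extend}
A segment $\gamma\colon[0,1)\to\widehat M$ on which $\varphi$ is bounded above extends to $[0,1]$.
\end{lemma}

\begin{proof}
If it does not extend, then $(1-s)\|\gamma'(s)\|>\delta$ for all $s$, by (b). By (a), $(\varphi\circ\gamma)''(s)\ge a\delta^2(1-s)^{-2}$ outside a discrete set. The first derivative is continuous, so we may integrate twice. We get $\varphi(\gamma(s))\ge-a\delta^2\log(1-s)-O(1)$, which is unbounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
Fix $o\in\widehat M$. Let $\mathcal E\subset\R^{n+1}$ be the set of $v$ such that the segment from $o$ with velocity $v$ is defined on $[0,1]$, and denote its endpoint by $\exp v$. The set $\mathcal E$ is open and star-shaped, and $\dev(\exp v)=\dev(o)+v$. In particular, $\exp$ is an open embedding.

We claim that $\mathcal E$ is convex. Let $v,w\in\mathcal E$, and let $T_\tau$ be the convex hull of $0,\tau v,\tau w$. The set $J$ of $\tau\in[0,1]$ with $T_\tau\subset\mathcal E$ is an interval containing $0$, open in $[0,1]$. For $\tau\in J$, the function $\varphi\circ\exp$ is convex on $T_\tau$. It is therefore bounded there by its maximum on $[0,v]\cup[0,w]$, independently of $\tau$. Let $\tau_0=\sup J$ and $u\in T_{\tau_0}$. Then $su\in T_{s\tau_0}\subset\mathcal E$ for $s<1$, and Lemma~\ref{lem:extend} gives $u\in\mathcal E$. Thus $\tau_0\in J$, so $J=[0,1]$ and the claim follows.

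Next, $\exp(\mathcal E)$ is closed. Let $q$ be a point of its closure, and let $U$ be a neighborhood of $q$ that $\dev$ maps homeomorphically onto a ball. The inverses of $\dev|_U$ and $\dev|_{\exp(\mathcal E)}$ agree at some point. They then agree on the whole intersection of their domains, which is convex. The vector $u:=\dev(q)-\dev(o)$ lies in the closure of $\mathcal E$, so $su\in\mathcal E$ for $0\le s<1$. For $s$ near $1$, the point $\exp(su)$ lies in $U$ and tends to $q$. Hence $u\in\mathcal E$ and $q=\exp u$.

As $\widehat M$ is connected, $\exp$ is onto. So $\dev$ is a homeomorphism onto an open convex cone. This cone contains no complete line: on such a line the positive concave function $f$ would be constant, whereas $\varphi$ is strictly convex. Its projectivization $\Omega$ is therefore properly convex, and $\widetilde M\to\Omega$ is a homeomorphism.
\end{proof}

We identify $\widetilde M$ with $\Omega$. Call the connected components of the preimages of the wedges, pages and binding \emph{tiles}, \emph{walls} and \emph{ridges}, respectively. Each is closed, connected and locally convex in $\Omega$, and hence convex by the Tietze--Nakajima theorem. On the cone over a tile, $-f^2$ is a single Lorentzian quadratic form. So the hyperbolic metric of a tile is the Klein metric of an ellipsoid containing it.

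Strict convexity now comes from an Euler characteristic count of the kind familiar in small cancellation theory.

\begin{proposition}\label{prop:strict}
If $k\ge6$, then $\Omega$ is strictly convex.
\end{proposition}

\begin{proof}
Fix a smooth $\Gamma$-invariant Riemannian metric on $\Omega$, and use it to measure lengths and areas. By compactness of $M$, it is uniformly equivalent to the Hilbert norm and to the hyperbolic metrics of the tiles. We first show that there is a constant $\kappa$ such that
\begin{equation}\label{eq:isop}
\operatorname{area}(\Delta)\le\kappa\bigl(\operatorname{length}(\partial\Delta)+1\bigr)
\end{equation}
for every compact projective triangle $\Delta\subset\Omega$.

Both sides depend continuously on the vertices, and a compact set meets only finitely many walls and ridges. So we may assume that $\Delta$ is generic: its vertices avoid the walls, its sides avoid the ridges and are transverse to the walls, and its interior is transverse to the walls and ridges.

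The tiles then cut $\Delta$ into convex polygons. Let this cell decomposition have $P$ polygons, $E$ edges, $I$ interior vertices and $b$ boundary vertices; it also has $b$ boundary edges. A side of $\Delta$ crosses each wall at most once, and a ball of radius one meets a bounded number of walls. Therefore
\[
b=O(\operatorname{length}(\partial\Delta)+1).
\]

Each interior vertex lies on a ridge and has degree $k\ge6$, so $I\le E/3$. Now take a polygon with no boundary edge, lying in a tile over $W_i$. All its vertices are interior, so its sides lie alternately over $F_i$ and $F_{i+1}$. It thus has an even number of sides, hence at least four. There are at most $b$ other polygons, and each has at least three sides. Counting sides gives $2E-b\ge4P-b$, that is, $P\le E/2$. By Euler's formula,
\[
1=I+b-E+P\le b-E/6,
\]
so $E<6b$. A convex hyperbolic polygon with $\nu$ sides has area less than $\pi\nu$. The total hyperbolic area of $\Delta$ is therefore less than $2\pi E<12\pi b$. This proves \eqref{eq:isop}.

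Suppose that $\Omega$ is not strictly convex. By Fact~\ref{fact:benoist}~(1), it has a plane section $T=\{[x_1:x_2:x_3]:x_i>0\}$. In logarithmic coordinates, the Hilbert metric on $T$ is that of a normed plane. For large $R$, the triangle
\[
\Delta_R:=\{x\in T:\ x_i\ge e^{-R}(x_1+x_2+x_3)\text{ for }i=1,2,3\}
\]
has sides of Hilbert length at most $R$ and contains a Hilbert ball of $T$ of radius $R/3$. Its perimeter is $O(R)$, while its area is at least a positive constant times $R^2$. This contradicts \eqref{eq:isop}.
\end{proof}

Propositions~\ref{prop:closing}, \ref{prop:structure}, \ref{prop:proper} and~\ref{prop:strict} together prove Theorem~\ref{thm:main}~(1).

\section{Family of Zariski-Dense Holonomies}
\label{sec:family}

Choose a base point of $\widetilde M$ over $N$, and normalize $D$ to be an admissible chart near it. Let $\Gamma_i\subset\Gamma$ be the stabilizer of the wall over $F_i$ that passes through the base point. This subgroup does not depend on the polygon. Its image $\rho(\Gamma_i)$ preserves $H_i$, $Q_{i-1}$ and $Q_i$.

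The group $\Gamma_i$ is the fundamental group of a compact hyperbolic manifold of dimension $n-1\ge2$ with totally geodesic boundary. Such a group is Zariski-dense: it is nonelementary, and the convex hull of its limit set is the whole wall, which has nonempty interior in $\HA^{n-1}$. Hence the Zariski closure of $\rho(\Gamma_i)$ has Lie algebra
\[
\mathfrak h_i:=\mathfrak{so}(Q_i|_{H_i})\simeq\mathfrak{so}(n-1,1),
\]
acting trivially on $L_i$. In particular, $H_i$ is the only hyperplane preserved by $\rho(\Gamma_i)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(3)}]
Let $\mathfrak g\subset\mathfrak{sl}(n+1,\R)$ be the Lie algebra of the Zariski closure of $\rho(\Gamma)$. The subalgebras $\mathfrak h_i$ and $\mathfrak h_{i+1}$ of $\mathfrak{so}(Q_i)$ are distinct, since $H_i\ne H_{i+1}$. Each is maximal, because the quotient module $\R^{n-1,1}$ is irreducible. Thus $\mathfrak g\supset\mathfrak{so}(Q_i)$ for every $i$.

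The quotient $\mathfrak{sl}(n+1,\R)/\mathfrak{so}(Q_i)\simeq V_2$ is irreducible as well. So, unless $\mathfrak g=\mathfrak{sl}(n+1,\R)$, all the algebras $\mathfrak{so}(Q_i)$ coincide. The forms $Q_i$ are then proportional, and in fact equal, since they agree on $\R^{n-2,1}$. In that case the cones $C_i$ tile one Euclidean plane with angles $\theta_i$, and $\Theta=2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~{\rm(2)}]
We return to the set $\mathcal A$ and the function $r$ of Proposition~\ref{prop:closing}. Applying an element of $GL^+(2,\R)$ to the rays $\R_{>0}e_i$ gives the rays of another point of $\mathcal A$, up to a rotation. It only rescales the vectors in the relations \eqref{eq:three}. So it conjugates the matrix \eqref{eq:B} by a positive diagonal matrix, and leaves $r$ unchanged.

Since $e_2$ is a positive combination of $e_1$ and $e_3$, every point of $\mathcal A$ can be moved in this way into
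\[
\mathcal A_0:=\{\alpha\in\mathcal A:\ \alpha_1=\alpha_2=\pi/3\}.
\]
This is an open convex subset of an affine space of dimension $k-3$, on which the analytic function $r-1$ takes both signs. Its zero set separates $\mathcal A_0$, and so contains an embedded open ball $\mathcal B$ of dimension $k-4$. The Perron eigenvector normalized by $x_1=1$ depends continuously on $\alpha\in\mathcal B$. The same is then true of the polygon, the charts and the holonomy $\rho_\alpha$. All these structures are strictly convex by Propositions~\ref{prop:proper} and~\ref{prop:strict}.

Suppose that $A\in PGL(n+1,\R)$ conjugates $\rho_\alpha$ to $\rho_{\alpha'}$, with $\alpha,\alpha'\in\mathcal B$. By uniqueness of the invariant hyperplanes, $A$ sends $H_i(\alpha)$ to $H_i(\alpha')$ for all $i$. So it preserves their intersection $\R^{n-2,1}$, and induces a projective transformation of $\R P^1$ sending $\R e_i(\alpha)$ to $\R e_i(\alpha')$. This transformation fixes the three distinct lines $\R e_1$, $\R e_2$, $\R e_3$, and is therefore the identity. Thus $\R e_i(\alpha)=\R e_i(\alpha')$ for all $i$. As all the angles lie in $(0,\pi)$, we conclude that $\alpha=\alpha'$.
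\end{proof}

\end{document}
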